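\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\RM{\mathbb{R}}
\def\CM{\mathbb{C}}
\def\HM{\mathbb{H}}
\def\KM{\mathbb{K}}
\def\RP{\RM{\rm P}}
\def\CP{\CM{\rm P}}
\def\HP{\HM{\rm P}}
\def\KP{\KM{\rm P}}
\def\Sp{\mathrm{Sp}}
\def\SO{\mathrm{SO}}
\def\U{\mathrm{U}}
\def\Ric{\mathrm{Ric}}
\def\e{\varepsilon}
\def\LL{\mathcal{L}}
\def\GG{\mathcal{G}}
\def\PP{\mathcal{P}}
\def\MM{\mathcal{M}}
\def\uu{\mathbf{u}}
\def\vv{\mathbf{v}}
\def\zz{\mathbf{z}}

\newtheorem{ath}{Theorem}[section]
\newtheorem{epr}[ath]{Proposition}
\newtheorem{elem}[ath]{Lemma}
\newtheorem{ecor}[ath]{Corollary}

\title[Twisted Joins and Einstein Metrics]{Twisted Joins and Einstein
Metrics on Rank One Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of pairwise non-homothetic Einstein metrics on
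a compact rank one symmetric space tends to infinity with the
dimension. On spheres, including the even-dimensional ones, it grows
at least logarithmically. In particular, every quaternionic projective
space of large dimension carries Einstein metrics other than the
symmetric one. The metrics are obtained by twisting and smoothing the
link of a product of two Ricci-flat cones.
\end{abstract}

\maketitle

\section{Introduction}

The search for non-standard Einstein metrics on spheres and projective
spaces began with Jensen \cite{je}, who found one on $S^{4k+3}$.
Ziller \cite{zi} classified the homogeneous examples. His list
contains only the symmetric metric on $S^{2k}$, $\CP^{2k}$ and
$\HP^k$. B\"ohm \cite{bo1} then constructed infinitely many Einstein
metrics on $S^5,\ldots,S^9$, and Sasakian geometry has provided
infinitely many on every sphere of odd dimension at least five
\cite{bgk,lst}.

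Progress in even dimensions has been slower. New metrics were found on
$S^6$ by Foscolo and Haskins \cite{fh}, on $S^8$ by Chi \cite{ch2}, on
$S^{10}$ by Nienhaus and Wink \cite{nw}, and on $S^{12}$ by Buttsworth
and Hodgkinson \cite{bh}; see also \cite{wa}. Nienhaus and Wink
conjectured that on all but finitely many even-dimensional spheres,
every Einstein metric of cohomogeneity one is round. Very recently,
Cao-Labora and Rodr\'iguez-V\'azquez \cite{cr} obtained inhomogeneous
Einstein metrics on certain complex projective spaces, starting with
$\CP^3$. We know of no published construction of a second Einstein
metric on $\HP^k$ for any $k\ge2$.

We address here the question of how many Einstein metrics these spaces
carry. Our main result says that \emph{for every integer $\nu$, every
compact rank one symmetric space of sufficiently large dimension
carries at least $\nu$ pairwise non-homothetic Einstein metrics of
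cohomogeneity one} (see Theorem \ref{main} and Corollary \ref{cross}).
On an even-dimensional sphere $S^n$ we find at least
$(\pi\sqrt3)^{-1}\log n-C$ of them. Thus the number which was expected
in \cite{nw} to be eventually equal to one is in fact unbounded.

The argument is perturbative and gives no explicit bound on the
dimension. It does not decide whether a fixed sphere of even dimension
$n\ge10$ carries infinitely many Einstein metrics.

Our starting point is the observation used by Moroianu and Ornea
\cite{mo} in their study of nearly K\"ahler sine-cones: a product of
two cones is a cone. It implies that the join of two positive Einstein
manifolds is Einstein, with two singular ends. In Section \ref{joins}
we take the join of a fixed manifold $L$ with a projective space of
large dimension, and twist it by the Hopf bundle. We show in Section
\ref{caps} that the twist removes the singularity at one end. At the
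other end the twist is a small perturbation. There we replace the cone
over $L$ by a smooth Ricci-flat manifold (Sections \ref{flat} and
\ref{neck}). The two pieces are matched in Section \ref{final}.

Several ingredients come from earlier work. The Ricci-flat manifolds
are due to B\"ohm \cite{bo1,bo2} and Chi \cite{ch1}. Smoothing a
singular Einstein space in cohomogeneity one, and counting solutions
by their oscillation about a cone, are ideas of B\"ohm \cite{bo1}.
They were developed in \cite{fh,nw}, and by Angenent and Knopf
\cite{ak} for shrinking Ricci solitons. The soliton equation is the
formal limit of our equations, in accordance with the principle that a
factor of large dimension relates Einstein metrics to the Ricci flow
\cite[Section 6]{pe}. The substitution \eqref{cheeger} is suggested by
Cheeger's deformation \cite{che}.

\section{Basics on twisted joins}\label{joins}

Let $\KM$ be $\CM$ or $\HM$, let $S^a$ (with $a=1$ or $3$) be its
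group of unit elements, and let $m=(a+1)k$ be the dimension of
$\KP^k$. We consider three cases.
\begin{itemize}
\item[(S)] $\KM=\HM$ and $L=S^3\times S^l$ with $2\le l\le5$. The
manifold $M$ is the unit sphere of $\HM^{k+1}\oplus\RM^{l+1}$, and
$G=\Sp_{k+1}\times\Sp_1\times\SO_{l+1}$.
\item[(H)] $\KM=\HM$ and $L=S^{l+3}$ with $l=4j\ge20$. The manifold
$M$ is the quaternionic projective space of
$\HM^{k+1}\oplus\HM^{j+1}$, and $G=\Sp_{k+1}\times\Sp_{j+1}$.
\item[(C)] $\KM=\CM$ and $L=S^{l+3}$ with $l=4j\ge20$. The manifold
$M$ is the complex projective space of $\CM^{k+1}\oplus\HM^{j+1}$, and
$G=\U_{k+1}\times\Sp_{j+1}$.
\end{itemize}
The case and the integer $l$ are fixed, whereas $k$ will be large. No
constant below depends on $k$. We put $d=l+3=\dim L$, so that
$n=m+d+1$ is the dimension of $M$.

The group $G$ acts on $M$ with cohomogeneity one. Its principal orbit
$P=(S^{m+a}\times L)/S^a$ is a bundle over $\KP^k$ with fibre $L$. The
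tangent bundle of $P$ is the sum of the horizontal space of the Hopf
connection, the tangent space to the $S^a$-orbits in $L$, its
complement in the $S^3$-orbits, and the remaining directions of $L$.
The respective ranks are
$$d_0=m,\qquad d_1=a,\qquad d_2=3-a,\qquad d_3=l.$$
Let $g_i$ be the metrics induced on these summands by the unit
spheres. We set $I=\{1,2,3\}$ in case (C) and $I=\{1,3\}$ otherwise.
Sums without a range run over $I$. We study the metrics
\begin{equation}\label{ansatz}
g=dt^2+f_0(t)^2g_0+\sum f_i(t)^2g_i .
\end{equation}
There are two singular orbits. At the first one, $\Sigma_0$, the
sphere $S^l$ collapses in case (S), and $L$ collapses in the other
cases. At the second one, $\Sigma_1=L/S^a$, the sphere $S^{m+a}$
collapses, so $f_0$ and $f_1$ vanish. The metric is smooth at a
singular orbit if, as functions of the distance to it, the vanishing
$f_i$ are smooth and odd with derivative $1$, and the others are
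smooth, even and positive.

The Ricci curvature is given by the submersion formulas
\cite[Chapter 9]{bes}. The eigenvalues of the Ricci tensor of $L$ are
$\rho_1=2/f_1^2$ and $\rho_3=(l-1)/f_3^2$ in case (S). In the other
cases they are
\begin{gather*}
\rho_1=\frac{2f_1^2}{f_2^4}+\frac{lf_1^2}{f_3^4},\qquad
\rho_2=\frac4{f_2^2}-\frac{2f_1^2}{f_2^4}+\frac{lf_2^2}{f_3^4},\qquad
\rho_3=\frac{l+8}{f_3^2}-\frac{2f_1^2+4f_2^2}{f_3^4},
\end{gather*}
where $f_2$ stands for $f_1$ in case (H). In all cases
$\rho_1=(a-1)f_1^{-2}+\Omega f_1^2$ with $\Omega$ independent of
$f_1$, and the other $\rho_i$, $i\in I$, are affine in $f_1^2$. With
$\theta:=f_1^2/f_0^2$, the eigenvalues for $P$ are
\begin{equation}\label{ric}
r_0=\frac{m+3a-1-2a\theta}{f_0^2},\qquad
r_1=\rho_1+\frac{m\theta}{f_0^2},\qquad r_i=\rho_i\quad(i>1).
\end{equation}

Put $x_i=f_i'/f_i$, $H=mx_0+\sum d_ix_i$ and $\LL u=u''+Hu'$. The
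equation $\Ric=g$ is equivalent (see \cite{ew}) to the system
\begin{equation}\label{ein}
\LL\log f_i=r_i-1,\qquad i\in\{0\}\cup I,
\end{equation}
together with the constraint
\begin{equation}\label{con}
Q:=H^2-mx_0^2-\sum d_ix_i^2=mr_0+\sum d_ir_i-(n-2).
\end{equation}
We shall use the Bianchi identity in the following form. Suppose that
$\LL\log f_i=r_i-1+\Gamma x_i$ for all $i\in\{0\}\cup I$ and some
function $\Gamma$. Let $\mathcal C$ be the left side of \eqref{con}
minus the right side. The scalar curvature of $P$ has derivative
$-2(mr_0x_0+\sum d_ir_ix_i)$, and therefore
\begin{equation}\label{bianchi}
\mathcal C'=-2H\mathcal C+2\Gamma Q .
\end{equation}

Let $g_L=\sum\kappa_i^2g_i$ be the Einstein metric with
$\rho_i=d-1$ which is a product in case (S), and is Jensen's metric
otherwise. The latter has $\kappa_1=\kappa_2$ and
$\kappa_1^2/\kappa_3^2=2/(l+6)$. The cone over $g_L$ is Ricci-flat,
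and so is the cone over a suitable multiple of the metric of $\KP^k$.
As in \cite{mo}, their product is the cone over the join, which is
therefore Einstein. After scaling, the join is given by
$$f_i^2=(n-1)\kappa_i^2\sin^2\frac t{\sqrt{n-1}},\qquad
f_0^2=\frac{(n-1)(m+3a-1)}{m-1}\cos^2\frac t{\sqrt{n-1}}.$$
These functions solve \eqref{ein} and \eqref{con} if the terms
containing $\theta$, which express the twist, are deleted from
\eqref{ric}. We introduce
$$N=m+d+3a,\quad \e=\frac1N,\quad w=N-f_0^2,\quad
\alpha_i=\log\frac{f_i}{\kappa_i\sqrt w},\quad D=w\frac d{dw}.$$
As $k\to\infty$, the join converges to $w=t^2$, $\alpha=0$. In terms
of $w$, equation \eqref{ein} for $i=0$ and the constraint read
\begin{gather}
\LL w=2\big(d+1-w+2a\theta-2(f_0')^2\big),\label{eqw}\\
Q=\sum d_i\rho_i+\frac m{f_0^2}(w-d-1-a\theta)-(d-1).\label{conw}
\end{gather}

Finally, we use linear coordinates $(u^\tau,u^\psi,u^\chi)$ on
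$\RM^I$, defined by
\begin{equation}\label{coord}
u_1=u^\tau+\tfrac ldu^\psi+2u^\chi,\qquad
u_2=u^\tau+\tfrac ldu^\psi-u^\chi,\qquad
u_3=u^\tau-\tfrac3du^\psi,
\end{equation}
and the maximum norm in these coordinates. In cases (S) and (H),
everything concerning $\chi$ is to be omitted.

\section{Einstein caps}\label{caps}

In this section we describe a family of solutions which close smoothly
at $\Sigma_1$.

\begin{epr}\label{cap}
There are constants $C_1,R_0$ with the following property. If
$R\ge R_0$ and $\e R\le1/R_0$, there is a continuous map
$\PP:\{\alpha\in\RM^I:|\alpha|\le\frac14\}\to\RM^I$ satisfying
\begin{equation}\label{dn}
|\PP(\alpha)|\le C_1\big(\e R+|\alpha|/R\big),
\end{equation}
such that every solution of \eqref{ein} and \eqref{con} which at some
time satisfies
$$w=R,\qquad w'>0,\qquad|\alpha|\le\tfrac14,\qquad D\alpha=\PP(\alpha)$$
continues to a smooth Einstein metric closing at $\Sigma_1$.
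\end{epr}

\begin{proof}
We use $w\in[R,N]$ as the independent variable. Put $z=\e w$ and
$\sigma=1/w$, and define $q$ by $(w')^2=4w(1-z)q$, that is,
$(f_0')^2=zq$. By \eqref{eqw},
\begin{equation}\label{op}
\LL=4\sigma(1-z)q\,D^2-2\big(1-\sigma(d+1+2a\theta-2q)\big)D .
\end{equation}
We define new unknowns by
\begin{equation}\label{cheeger}
h_1^{-2}=f_1^{-2}-f_0^{-2},\qquad h_i=f_i\quad(i>1),
\end{equation}
and write $b_i=h_i/\sqrt w=\kappa_ie^{\xi_i}$ and $p=D\xi$. Then
$$\theta=\frac{zb_1^2}{zb_1^2+1-z},\qquad
1-\theta=\frac{1-z}{zb_1^2+1-z},\qquad f_1^2=(1-\theta)h_1^2.$$
From now on we regard $(z,\sigma,\xi,p)$ as independent variables in
the set
$$\mathcal K=[0,1]\times[0,\sigma_0]\times\{|\xi|\le1\}\times\{|p|\le1\},$$
where $\sigma_0$ is small. Let $\hat\rho_i=w\rho_i$, which is the
value of $\rho_i$ at the radii $\sqrt{1-\theta}\,b_1$ and $b_i$
($i>1$). The functions $\theta$, $(1-z)\hat\rho_1$ and $\hat\rho_i$
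($i>1$) are analytic on $\mathcal K$. The same holds for
$\lambda:=m\e=1-(d+3a)\sigma z$ and for $\eta_i:=2(1-z)D\log f_i$,
since
$$\eta_1=(1-z)(1-\theta)(1+2p_1)-\theta z,\qquad
\eta_i=(1-z)(1+2p_i)\quad(i>1).$$
After multiplication by $\sigma(1-z)$, the constraint \eqref{conw}
becomes
\begin{multline}\label{q}
q\Big[\big(\lambda-\sigma\sum d_i\eta_i\big)^2-\sigma z\lambda
-\sigma^2\sum d_i\eta_i^2\Big]\\
=\lambda\big(1-\sigma(d+1+a\theta)\big)-\sigma(1-z)(d-1)
+\sigma^2(1-z)\sum d_i\hat\rho_i .
\end{multline}
The bracket and the right side both equal $1$ when $\sigma=0$. Hence,
for $\sigma_0$ small, the bracket is positive and \eqref{q} defines a
positive analytic function $q$ on $\mathcal K$. At $z=1$ both equal
$\lambda^2+(2a-1)\sigma\lambda+a(a-1)\sigma^2$. At $z=0$, $\xi=p=0$,
both equal $1-2d\sigma+d(d-1)\sigma^2$. Consequently
\begin{equation}\label{q1}
q=1\quad\text{on each of the sets }\{\sigma=0\},\ \{z=1\},\
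\{z=0,\ \xi=p=0\}.
\end{equation}

We next compute the equation for $h_1$. With $u=\log(f_0/h_1)$ we have
$\log(f_1/f_0)=-\frac12\log(1+e^{2u})$, and thus
\begin{align*}
-(1-\theta)\big(\LL u+2\theta(u')^2\big)&=r_1-r_0\\
&=(1-\theta)\Big(\Omega h_1^2+\frac{a-1}{f_1^2}
-\frac{m+2a}{f_0^2}\Big).
\end{align*}
Moreover $(u')^2=\sigma q(1+2(1-z)p_1)^2/(1-z)$ and
$f_0^{-2}=\sigma z/(1-z)$. It follows that
$\LL\log h_i=\sigma E_i-1$, where $E_i=\hat\rho_i$ for $i>1$ and
$$E_1=\rho_1(b)
+\frac{2\theta q\,(1+2(1-z)p_1)^2+2z(a-1-a\theta)}{1-z}.$$
By \eqref{q1} the numerator vanishes at $z=1$, so $E_1$ is analytic on
$\mathcal K$. The numerator also vanishes at $z=0$. Using \eqref{op}
we arrive at
\begin{equation}\label{red}
\frac{d\xi}{dw}=\sigma p,\qquad
2(1-z)\frac{dp}{dw}=p+\sigma\GG(z,\sigma,\xi,p),
\end{equation}
where
$$\GG_i=\frac{1-q}{\sigma q}\,p_i
+\frac{E_i-(d+1+2a\theta-2q)(1+2p_i)}{2q}.$$
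The map $\GG$ does not depend on $k$. By \eqref{q1} it is analytic on
$\mathcal K$ and $\GG(0,\sigma,0,0)=0$. Let $C_0\ge1$ be a bound for
$\GG$ and for its Lipschitz constant in each argument.

Given $|\xi^0|\le\frac12$, we solve \eqref{red} by means of the
integral equations
\begin{equation}\label{int}
\begin{split}
\xi(w)&=\xi^0+\int_R^wp(x)\frac{dx}x,\\
p(w)&=-\frac N2\int_0^1x^{N/2-1}(\sigma\GG)\big(N-x(N-w)\big)\,dx .
\end{split}
\end{equation}
The last expression is an average of $-\sigma\GG$ over $[w,N]$, where
$\sigma\le1/w$. Take $R\ge\max(4C_0,1/\sigma_0)$ and use the norm
$\|p\|=\sup w|p(w)|$ on continuous functions. Since
$|\xi-\xi^0|\le\|p\|/R$, the right side of \eqref{int} maps the ball
$\|p\|\le C_0$ to itself, with Lipschitz constant at most
$2C_0/R\le\frac12$. Its fixed point depends continuously on $\xi^0$.
We have $|\GG|\le C_0(z+|\xi|+|p|)$, $\sigma z=\e$ and
$\sigma(1+\log(w/R))\le1/R$. Hence
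$\sup|p|\le C_0(\e+|\xi^0|/R+\sup|p|/R)$, and so
\begin{equation}\label{supp}
\sup|p|\le2C_0\big(\e+|\xi^0|/R\big).
\end{equation}
With $\xi(N)$ prescribed instead of $\xi(R)$, the same map is a
contraction on the holomorphic functions close to $p(N)$ on a small
disc about $w=N$. Thus the solution is analytic at $w=N$.

Conversely, this solution defines an Einstein metric. Define $q$ by
\eqref{q}, define $t$ by $w'=2\sqrt{w(1-z)q}$, and define the $f_i$ by
\eqref{cheeger}. Then \eqref{con} holds and $Q>0$. The operator
$\tilde\LL$ on the right of \eqref{op} has the same principal part as
$\LL$, so $\LL=\tilde\LL+\Gamma\,d/dt$ for some function $\Gamma$. It
satisfies \eqref{eqw} identically. Read backwards, our computation
therefore gives $\tilde\LL\log f_i=r_i-1$ for all $i\in\{0\}\cup I$.
Now \eqref{bianchi} shows that $\Gamma=0$.

Near $w=N$, the functions $h_i$ and $(f_0')^2=zq$ are analytic in
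$f_0^2$, and $zq=1$ at $f_0=0$. Since
$f_1=f_0(1+f_0^2/h_1^2)^{-1/2}$, the metric is smooth at $\Sigma_1$.

At $w=R$ we have $z=\e R$ and $\theta=O(\e R)$. Hence $\xi^0$ is a
continuous function of the value of $\alpha$ there, with
$\xi^0=\alpha+O(\e R)$, and $D\alpha=p+O(\e R)$. We define
$\PP(\alpha)$ to be this value of $D\alpha$. Then \eqref{dn} follows
from \eqref{supp}. Finally, the values of $w$, $\alpha$ and $D\alpha$
determine $w'>0$ through \eqref{q}. The last assertion thus follows
from uniqueness for the system \eqref{ein}.
\end{proof}

\section{Ricci-flat smoothings of the cone}\label{flat}

We now turn to the solutions starting at $\Sigma_0$, which we place at
$t=0$. They depend on a scale $\delta>0$, on $w_0=w(0)$ and, in case
(C) only, on a further parameter $\gamma$. Let $(\tau,\psi,\chi)$ be
the coordinates \eqref{coord} of the vector $(\log(f_i/\kappa_i))$. In
cases (H) and (C), the round metrics on $L$ correspond to $\chi=0$ and
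$\psi=\psi_0:=\log(\kappa_3/\kappa_1)>0$.

\begin{elem}\label{local}
For small $\delta,\e,w_0,\gamma$ there is a smooth Einstein metric
\eqref{ansatz} near $\Sigma_0$ with $w(0)=w_0$, such that
$f_1(0)=\delta$ in case {\rm(S)}, and
$$\psi=\psi_0-(t/\delta)^2+O(t^4),\qquad
\chi=\gamma(t/\delta)^2+O(t^4)$$
in the other cases. The functions $f_i(\delta t)/\delta$ and
$(w(\delta t)-w_0)/\delta^2$ extend analytically to a neighbourhood of
the origin in the variables $(t,\delta,\e,w_0,\gamma)$.
\end{elem}

\begin{proof}
This is the initial value problem of \cite{ew}, but we need to follow
the parameters. The integer $m$ enters \eqref{eqw} and the equations
\eqref{ein} with $i\in I$ only through
$$\hat m:=\frac m{f_0^2}=\frac{1-(d+3a)\e}{1-\e w}
\qquad\text{and}\qquad\frac1{f_0^2}=\frac\e{1-\e w}.$$
The rescaled equations are therefore analytic in the parameters. Write
each rescaled $f_i$ as $te^{y_i}$ if it vanishes at $\Sigma_0$, and as
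$e^{y_i}$ otherwise. We obtain an analytic system, even in $t$, with a
regular singular point at $t=0$, and we look for a solution vanishing
there.

In case (S) the indicial matrix is triangular. Its diagonal entries
are $\nu(\nu+l-1)$, twice, and $(\nu+1)(\nu+2l-2)$, so there is no
positive root. In the other cases the entries are $\nu(\nu+d-1)$ for
$w$, $(\nu+1)(\nu+2d-2)$ for $y^\tau$, and $(\nu-2)(\nu+d+1)$ for
$y^\psi$ and $y^\chi$. The inhomogeneous terms of order $t^2$ in the
equations for the $y_i$ do not depend on $i$. Hence the coefficients
of $t^2$ in $y^\psi$ and $y^\chi$ are free. Once they are chosen,
there is a unique formal solution in powers of $t^2$. By the
Briot--Bouquet theorem it converges and is analytic in the parameters.

The resulting metric is smooth at $\Sigma_0$. By \eqref{bianchi}, the
product of $\mathcal C$ with the squared volume of the orbit is
constant. Since $\mathcal C=O(t^{-2})$ and the volume is $O(t^2)$, we
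get $\mathcal C=0$.
\end{proof}

As long as $\tau'>0$, we may use $\tau$ as the independent variable.
We denote $d/d\tau$ by a dot and put
$$s=e^{2\tau},\qquad W=s(\tau')^2,\qquad v=\frac{dw}{ds},\qquad
T=s\hat m\theta .$$
The function $S=s\sum d_i\rho_i$ depends only on $(\psi,\chi)$. Let
$$F=-\frac d{6l}\,\partial_\psi S,\qquad
B=s\LL\tau=\frac Sd-s+\frac adT .$$
In case (C) we have
$\rho_1-\rho_2=(f_1^2-f_2^2)(4f_2^{-4}+lf_3^{-4})$, so
$s(\rho_1-\rho_2)=3V\chi$ for a smooth \emph{positive} function
$V(\psi,\chi)$. Also $\partial_\chi S=-12V\chi$. Hence $S$ and $F$
differ from their values at $\chi=0$ by $O(\chi^2)$. Since
$s\LL u=W\ddot u+B\dot u$ and $H=\tau'(d-\hat msv)$, the system
\eqref{ein} becomes
\begin{equation}\label{sys}
\begin{cases}
W\ddot\psi+B\dot\psi=F+\frac a3T,\\
W\ddot\chi+B\dot\chi=V\chi+\frac13T,\\
\frac12\dot W+(d-1-\hat msv)W=B,\\
W(\dot v+2v)+Bv=d+1-w+2a\theta-2sv^2W/f_0^2,\\
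\dot w=2sv .
\end{cases}
\end{equation}

Put $K=-\partial_\psi F(0,0)$ and $\mathcal I(\nu)=\nu^2+(d-1)\nu+K$.
In case (S) we find $K=2(d-1)$, and the roots of $\mathcal I$ are
$-\mu\pm i\omega$, with
\begin{equation}\label{mu}
\mu=\frac{l+2}2,\qquad\omega=\frac12\sqrt{(l+2)(6-l)}>0.
\end{equation}
In cases (H) and (C) we find
$$K=\frac{2(l+2)(l+4)(l+6)}{l^2+14l+36}\in(l+1,2l).$$
Then $\mathcal I(-2)<0<\mathcal I(-1)$, so the roots are $-\mu$ and
$-\mu'$ with $1<\mu<2<\mu'$. In these cases we set $\omega=0$.

When all four parameters vanish, the rescaled solution of Lemma
\ref{local} is a Ricci-flat metric. It is B\"ohm's metric on
$S^3\times\RM^{l+1}$ \cite{bo2} or Chi's metric on $\RM^{l+4}$
\cite{ch1}. It solves \eqref{sys} with $s,w,\theta,\chi$ replaced by
$0$. We need its precise asymptotics.

\begin{elem}\label{bubble}
This solution exists for all $\tau$, and
$(\psi,\dot\psi,W,v)\to(0,0,1,1)$ as $\tau\to\infty$. Moreover
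$$\psi=\mathrm{Re}\big(c_*e^{(-\mu+i\omega)\tau}\big)+o(e^{-\mu\tau}),$$
and this expansion may be differentiated once. Here $c_*\ne0$, and
$c_*>0$ in cases {\rm(H)} and {\rm(C)}.
\end{elem}

\begin{proof}
The constraint and the third equation of \eqref{sys} give
$$W\Big(d(d-1)-\frac{3l}d\dot\psi^2\Big)=S(\psi),\qquad
\dot W=-\frac{6l}{d^2}W\dot\psi^2 .$$
In case (S), the function $S$ is proper, and its only critical point
is the minimum $S(0)=d(d-1)$. In the other cases, $S$ decreases from
$+\infty$ to $d(d-1)$ on $(-\infty,0]$ and increases on $[0,\psi_0]$.
There $d(d-1)W$ starts at the value $S(\psi_0)$ and immediately drops
below it.

In all cases it follows that $W\ge1$, and that $(\psi,\dot\psi,W)$
stays for large $\tau$ in a compact set containing no equilibrium
other than $(0,0,1)$. By LaSalle's principle it converges to this
point. The linear equation for $v$ then gives $v\to1$. Eliminating
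$W$, we obtain the planar system
\begin{equation}\label{planar}
\ddot\psi=\Big(d-1-\frac{3l}{d^2}\dot\psi^2\Big)
\Big(d\,\frac FS-\dot\psi\Big).
\end{equation}
The origin is a sink with characteristic polynomial $\mathcal I$. A
non-constant solution tending to such a sink is asymptotic to a
non-zero solution of the linearized system \cite[Chapter 13, \S4]{cl}.
This proves the lemma in case (S).

In the other cases it suffices, since $\mu'>2$, to show that
$\psi\ge ce^{-2\tau}$ for large $\tau$ and some $c>0$. For
$0<\psi<\psi_0$ put $x=f_1^2/f_3^2\in(\frac2{l+6},1)$ and
$\varphi=1-e^{-2\psi}=1-\frac2{(l+6)x}$. The formulas for the $\rho_i$
give $d\,F/S=-(1-J)\varphi$, where
$$J=\frac{6-(l+18)x+(l^2+6l+18)x^2}{6+l(l+8)x-3lx^2}
\ge\frac6{(l+2)(l+9)x}.$$
Here we used $(l^2+6l+18)x\ge2l\ge l+18$ and $6\le3(l+6)x$. At a point
where $\dot\psi=-\varphi$, equation \eqref{planar} yields
$$\frac d{d\tau}(\dot\psi+\varphi)
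\ge\frac\varphi x\Big(\frac{6(l+1)}{(l+2)(l+9)}-\frac4{l+6}\Big)>0 .$$
As $\dot\psi+\varphi$ is initially positive, it remains so while
$\psi>0$. Thus $\dot\psi>-\varphi\ge-2\psi$. This shows that $\psi$
stays positive and satisfies the required bound.
\end{proof}

\section{Solutions close to the cone}\label{neck}

For $\e=0$, the system \eqref{sys} has the solution $\psi=\chi=0$,
$W=v=1$, $w=s$, which is the limit of the joins. Put $y=w-s$,
$U=W-1$ and $c_0=a\kappa_1^2/d$. Linearizing at this solution, in $\e$
as well as in the unknowns, gives
\begin{equation}\label{lin1}
\ddot\psi+(d-1-s)\dot\psi+K\psi=\tfrac a3\kappa_1^2\,\e s^2
\end{equation}
and
\begin{equation}\label{lin2}
\begin{cases}
sU_s+(d-1-s)U-sy_s=\e\big((1+c_0)s^2-(d+3a)s\big),\\
2sy_{ss}+(d+1-s)y_s+y+2U=\e\big(2(dc_0-1)s-c_0s^2\big).
\end{cases}
\end{equation}

A series $\sum A_\nu s^{\nu}$ solves the homogeneous form of
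\eqref{lin1} if $\mathcal I(2\nu)A_\nu=2(\nu-1)A_{\nu-1}$. We thus
obtain a homogeneous solution $\Psi$ and a particular solution
$\e\tilde\Psi$ of the form
$$\Psi=s^{(-\mu+i\omega)/2}\Big(1+\sum_{r\ge1}\Psi_rs^r\Big),\qquad
\tilde\Psi=\sum_{r\ge2}\tilde\Psi_rs^r,$$
where both series are entire. All $\tilde\Psi_r$ are positive. In
cases (H) and (C), \emph{all $\Psi_r$ are negative}, because
$0<\mu<2$.

The system \eqref{lin2} has the particular solution
$U=-\e(1+3c_0)s$, $y=\e\tilde Z$, where
$$\tilde Z=3(a-dc_0)(s-d-1)+c_0s^2 .$$
Its homogeneous form is solved by $y=Z=\sum_{r\ge0}Z_rs^r$ and
$U=Z_1s/d-\sum_{r\ge2}Z_rs^r$, where
$$Z_0=1,\quad Z_1=\frac{-1}{d+1},\quad Z_2=\frac1{d(d+1)(d+3)},\quad
Z_{r+1}=\frac{Z_r}{2r+d+1}\ \ (r\ge2).$$
The other two exponents of the system for $(U,y_s,y)$ at $s=0$ are
$-(d+1)/2$ and $-(d-1)$. Hence a homogeneous solution with
$(U,y_s,y)=O(s^{-\mu/2})$ is a multiple of this one. We set
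$$\Phi_\delta=\mathrm{Re}\big(c_*\delta^{\mu-i\omega}\Psi\big)
+\e\tilde\Psi .$$

In case (C) the variable $\chi$ may grow quickly, so we introduce a
temporary truncation. Given $\Theta>0$, let
$\bar\chi=\max(-\Theta,\min(\chi,\Theta))$. For $s\ge\delta^2$, we
replace $\chi$ by $\bar\chi$ in the arguments of $S$, $F$, $V$ and
$\theta$ in \eqref{sys}. The new system is locally Lipschitz, and its
second equation has linear growth in $(\chi,\dot\chi)$. In the rest of
this section we continue the solutions of Lemma \ref{local} by the
truncated system.

\begin{epr}\label{pass}
Fix $A>0$, and assume that $\e,\Theta\le A\delta^\mu$ and
$|w_0|,|\gamma|\le\sqrt\delta$. Given a compact interval of values
$s>0$, the solution is defined on it for all small $\delta$. There is
a number $\beta$ with $|\beta-w_0|\le\frac12\sqrt\delta$ such that
$$\psi=\Phi_\delta+o(\delta^\mu),\qquad
w-s=\beta Z+\e\tilde Z+o(\delta^\mu+|\beta|)$$
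in $C^1$ on that interval as $\delta\to0$, uniformly in the other
parameters.
\end{epr}

\begin{proof}
Put $\uu=(\psi,\dot\psi)$ and $\vv=(W-1,v-1)$. As long as $\uu,\vv,y$
are small and $s$ is bounded, \eqref{sys} gives
\begin{equation}\label{est}
\begin{cases}
\dot\uu=A_1\uu+O\big((|\uu|+|\vv|+s)|\uu|+\e s+\Theta^2\big),\\
\dot\vv=A_2\vv+O\big(|y|+(|\vv|+s)|\vv|+|\uu|^2+\e s+\Theta^2\big),\\
\dot y=O(s|\vv|).
\end{cases}
\end{equation}
The constant matrix $A_1$ has characteristic polynomial $\mathcal I$,
and $A_2$ has eigenvalues $-(d+1)$ and $-2(d-1)$. On compact intervals
of $\tau-\log\delta$, Lemma \ref{local} and continuous dependence show
that $(\uu,\vv)$ converges to the solution of Lemma \ref{bubble}, and
that $y=w_0+O(\delta^2)$.

{\sc Step 1:} \emph{A rough bound.} Fix a small $\eta>0$. Choose
$\tau_1=\log\delta+\mathrm{const}$ such that $X=(\uu,\vv)$ satisfies
$|X(\tau_1)|\le\eta/2$, and define $\tau_2$ by $e^{2\tau_2}=\eta$.
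Below, $C$ is independent of $\eta$, whereas $C'$ may depend on it.
All eigenvalues of $A_1$ and $A_2$ have real part less than $-1$. In a
suitable Euclidean norm we therefore have
$\frac d{d\tau}|X|\le-|X|+C\sqrt\delta$, as long as $|X|\le\eta$,
$|y|\le2\sqrt\delta$ and $\tau\le\tau_2$. Integration gives
\begin{equation}\label{rough}
|X|\le\tfrac\eta2e^{\tau_1-\tau}+C\sqrt\delta,\qquad
|y-w_0|\le C'\delta+C\eta\sqrt\delta .
\end{equation}
By continuity, these bounds hold on all of $[\tau_1,\tau_2]$. In
particular $(X,y)(\tau_2)\to0$. Hence the solution exists on any given
compact interval of values $s>0$, and $(X,y)\to0$ there.

{\sc Step 2:} \emph{The function $\psi$.} The vector
$\zz=\delta^{-\mu}e^{\mu\tau}\uu$ satisfies
$$\dot\zz=(A_1+\mu)\zz
+O\big((|X|+s)|\zz|+e^{\mu\tau}(s+\delta^\mu)\big),$$
and $e^{(A_1+\mu)\tau}$ is bounded for $\tau\ge0$. By \eqref{rough},
the integral of $|X|+s$ over $[\tau_1,\tau_2]$ is bounded. Gronwall's
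inequality shows that $\zz$ is bounded there, and then on compact
intervals of $s$.

For large $\ell$, the integral of the error term over
$[\log\delta+\ell,-\ell]$ is $O(e^{-\ell})+o(1)$. We apply Duhamel's
formula from the left endpoint, where Lemma \ref{bubble} describes
$\zz$. It follows that the supremum over this interval of
$$\delta^{-\mu}e^{\mu\tau}\,
\big|\psi-\mathrm{Re}(c_*\delta^{\mu-i\omega}e^{(-\mu+i\omega)\tau})\big|$$
tends to zero if first $\delta\to0$ and then $\ell\to\infty$.

Now take any sequence of parameters with $\delta\to0$. Along a
subsequence, $\delta^{-\mu}(\psi-\Phi_\delta)$ converges locally in
$C^1$ to a solution of the homogeneous form of \eqref{lin1}. We have
just shown that this solution is $o(s^{-\mu/2})$ as $s\to0$. Both
roots of $\mathcal I$ have real part at most $-\mu$, so it is zero.

{\sc Step 3:} \emph{The function $w$.} Define $\beta$ by requiring
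$y=\beta Z+\e\tilde Z$ at $s=\eta$. For small $\eta$, \eqref{rough}
gives $|\beta-w_0|\le\frac12\sqrt\delta$. Put
$$\Lambda=\delta^\mu+|\beta|,\qquad
\varpi=\delta^\mu e^{-\mu\tau}+\Lambda,\qquad
Y=\sup_{[\tau_1,\tau_2]}|\vv|/\varpi .$$
The weight $\varpi$ is decreasing. Integrating the last equation of
\eqref{est} backwards from $\tau_2$ therefore gives
$|y|\le(C'+C\eta Y)\varpi$. By Step 2 we have $|\uu|^2\le C'\varpi$.
Since $d+1>\mu$, Duhamel's formula for $\vv$ yields
$Y\le C'+C\eta Y$. Thus $Y$ is bounded if $\eta$ was chosen small.

Consequently $(\vv,y)/\Lambda$ is bounded by $C'(1+s^{-\mu/2})$ on
$[\tau_1,\tau_2]$, and it is bounded on compact intervals of $s$.
Along a subsequence, $(y-\beta Z-\e\tilde Z)/\Lambda$ converges
locally in $C^1$ to the $y$-component of a homogeneous solution of
\eqref{lin2} which is $O(s^{-\mu/2})$. The limit is a multiple of $Z$
vanishing at $s=\eta$, so it is zero.
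\end{proof}

For fixed $R>1$ and small $\delta$, there is thus a unique point near
$s=R$ at which $w=R$. We call it the \emph{matching point}. It depends
continuously on the parameters, and $w'>0$ there.

\begin{elem}\label{chi}
In case {\rm(C)} there is a constant $C_2\ge2$, depending only on $l$,
with the following property. Under the assumptions of Proposition
\ref{pass}, for small $\delta$ and for either sign,
$$\sup(\pm\chi)\le C_2\max\big(\pm D\chi,\ \e R^2\big).$$
The supremum is taken up to the matching point, where $D\chi$ is
evaluated. If $\gamma=\pm\sqrt\delta$, then also
$\sup(\pm\chi)\ge\sqrt\delta/C_2$.
\end{elem}

\begin{proof}
The pair $(\psi,W)$ stays near the closure of the trajectory of Lemma
\ref{bubble}, which is compact in this case. The second argument of
$S$ and $V$ tends uniformly to zero. Hence $W,B\le C$, $V\ge1/C$ and
$0\le T\le C\e R^2$, with $C$ depending only on $l$. Fix $\nu>0$ with
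$C(\nu^2+\nu)<1/C$. Let $\tau_R$ be the matching point, choose
$E>\max(\pm\dot\chi(\tau_R),0)/\nu$, and put
$$u=\pm\chi-Ee^{\nu(\tau-\tau_R)}-C^2\e R^2 .$$
Then $W\ddot u+B\dot u-Vu>0$, so $u$ has no positive interior maximum.
It is negative near $-\infty$, and $\dot u(\tau_R)<0$. Thus $u\le0$.
Since $\dot\chi=(2+o(1))D\chi$ at $\tau_R$, the first assertion
follows.

In Lemma \ref{local}, the function $\chi$ vanishes identically when
$\gamma=\e=0$. By analyticity,
$\chi(\delta t)=\gamma t^2+O((|\gamma|+\e)t^4)$. Evaluating at a small
fixed $t$ gives the second assertion.
\end{proof}

\section{Einstein metrics on spheres and projective spaces}\label{final}

We can now state and prove our main result.

\begin{ath}\label{main}
{\rm(i)} There is a constant $C$ such that, for $l\in\{2,3,4,5\}$ and
$n\equiv l\pmod4$, the sphere $S^n$ carries at least
$$\frac1\pi\sqrt{\frac{6-l}{l+2}}\,\log n-C$$
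pairwise non-homothetic Einstein metrics.

{\rm(ii)} For every $j\ge5$ there is an integer $r_j$ such that, for
all $r\ge r_j$, the manifold $\HP^r$ carries an Einstein metric
invariant under $\Sp_{r-j}\times\Sp_{j+1}$, and $\CP^r$ carries an
Einstein metric invariant under $\U_{r-2j-1}\times\Sp_{j+1}$. The
metrics corresponding to different values of $j$ are not homothetic.

All these metrics have positive scalar curvature, and their isometry
groups act with cohomogeneity exactly one.
\end{ath}

\begin{proof}
For the explicit functions of $s$ introduced in Section \ref{neck}, we
write $D=s\,d/ds$. Suppose that $u$ is a real power of $s$ times an
entire series whose coefficients are eventually positive. Then $u$
grows faster than every power of $s$, and $Du/u\to\infty$. We may
therefore fix $R\ge\max(R_0,10C_1(1+C_2))$ such that, at $s=R$,
\begin{equation}\label{R1}
D(Z/s)\ge2Z/s>0,\qquad|\tilde Z/s|+|D(\tilde Z/s)|\le R^2,
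\end{equation}
and such that in cases (H) and (C) also
\begin{equation}\label{R2}
D\tilde\Psi>|\tilde\Psi|+R^2,\qquad-D\Psi>|\Psi| .
\end{equation}
In cases (S) and (H) we take $C_2=2$. Put
$$\Pi(\delta)=|\Phi_\delta(R)|+|D\Phi_\delta(R)|+\e R^2 .$$
Existence will follow from the next lemma.

\begin{elem}\label{match}
For every $A\ge1$ there is $\bar\delta>0$ with the following property.
Let $[\delta_-,\delta_+]\subset(0,\bar\delta]$ be an interval on which
$A^{-1}\delta^\mu\le\Pi(\delta)\le A\delta^\mu$. Suppose that
$D\Phi_\delta(R)$ has opposite signs at the two endpoints, and that
$|D\Phi_\delta(R)|\ge\Pi(\delta)/2$ at both. Then a solution from
Lemma \ref{local}, with $\delta\in(\delta_-,\delta_+)$ and
$|w_0|,|\gamma|\le\sqrt\delta$, extends to a smooth Einstein metric on
$M$.
\end{elem}

\noindent{\em Proof of the lemma.} We take $\Theta=C_2\Pi(\delta)$, and
let $(w_0,\delta,\gamma)$ range over the cube
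$$|w_0|\le\sqrt\delta,\qquad\delta_-\le\delta\le\delta_+,\qquad
|\gamma|\le\sqrt\delta,$$
which is a square in cases (S) and (H). Since $\e\le\Pi$, Propositions
\ref{cap} and \ref{pass} apply if $\bar\delta$ is small.

At the matching point, $\alpha$ has coordinates
$(\frac12\log(s/w),\psi,\chi)$. Let $\bar\alpha$ be obtained from it
by replacing $\chi$ with $\bar\chi$. We consider the continuous map
$$\MM=D\alpha-\PP(\bar\alpha)$$
from the cube to $\RM^I$. Proposition \ref{pass} gives
\begin{gather*}
\alpha^\psi=\Phi_\delta(R)+o(\Pi),\qquad
D\alpha^\psi=D\Phi_\delta(R)+o(\Pi),\\
D^r\alpha^\tau=-\tfrac12D^r\big((\beta Z+\e\tilde Z)/s\big)(R)
+o(\Pi+|\beta|),\qquad r=0,1 .
\end{gather*}
By \eqref{R1} we get $|\alpha^\tau|\le|D\alpha^\tau|+\Pi$, so
$|\bar\alpha|\le|D\alpha^\tau|+C_2\Pi$. The estimate \eqref{dn} and
the choice of $R$ now give
\begin{equation}\label{small}
|\PP(\bar\alpha)|\le\tfrac1{10}\big(\Pi+|D\alpha^\tau|\big).
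\end{equation}

On the faces $w_0=\pm\sqrt\delta$ we have
$\pm\beta\ge\frac12\sqrt\delta$, whereas $\Pi=o(\sqrt\delta)$. By
\eqref{small}, $\mp\MM^\tau>0$ there.

At any point where $\MM^\tau=0$, \eqref{small} implies
$|\PP(\bar\alpha)|\le\Pi/9$. If such a point lies on a face
$\delta=\delta_\pm$, then $\MM^\psi$ has the sign of
$D\Phi_\delta(R)$. If it lies on a face $\gamma=\pm\sqrt\delta$, then
Lemma \ref{chi} gives $\pm D\chi>\Pi$, so $\pm\MM^\chi>0$.

Identify the cube with a product of intervals $[-1,1]$, oriented
according to these signs. First deform $\MM^\psi$ and $\MM^\chi$
linearly to the corresponding coordinate functions, keeping $\MM^\tau$
fixed. Then deform $\MM^\tau$ in the same way. No zero occurs on the
boundary during either homotopy. Hence $\MM$ has non-zero degree, and
it vanishes at an interior point.

At this point $|D\chi|\le\Pi/9$. Lemma \ref{chi} then gives
$|\chi|\le\Theta$ up to the matching point, so the truncation has no
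effect. The solution thus satisfies \eqref{ein}, and it satisfies
\eqref{con} by \eqref{bianchi}. It is smooth at $\Sigma_0$ by Lemma
\ref{local}, and closes smoothly at $\Sigma_1$ by Proposition
\ref{cap}. This proves the lemma.

\medskip

We now exhibit intervals to which the lemma applies.

{\sc Case 1:} \emph{Spheres.} The real and imaginary parts of $\Psi$
are independent solutions of a second order linear equation. Hence
$\Psi(R)$ and $D\Psi(R)$ are linearly independent over $\RM$. The
zeros of $\mathrm{Re}(c_*\delta^{\mu-i\omega}\Psi(R))$ therefore form
a sequence $\delta_r=\delta_0e^{-\pi r/\omega}$, $r\in\mathbb Z$, and
$$\mathrm{Re}\big(c_*\delta_r^{\mu-i\omega}D\Psi(R)\big)
=(-1)^rc\,\delta_r^\mu,\qquad c\ne0 .$$
It follows that there are constants $A$ and $c'>0$ such that
$[\delta_{r+1},\delta_r]$ satisfies the hypotheses of Lemma
\ref{match} whenever
$$\delta_r\le\bar\delta\qquad\text{and}\qquad\e\le c'\delta_{r+1}^\mu .$$
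As $1/\e=n+8$, the number of such $r$ is at least
$\frac\omega{\pi\mu}\log n-C$. By \eqref{mu}, this is the number
stated in (i). The resulting metrics have distinct values of $\delta$.

{\sc Case 2:} \emph{Projective spaces.} Here
$\Phi_\delta=c_*\delta^\mu\Psi+\e\tilde\Psi$ with $c_*>0$. Define
$\delta_\pm$ by $\delta_-^\mu=c'\e$ and $\delta_+^\mu=\e/c'$. For a
small fixed $c'>0$, the inequalities \eqref{R2} show that
$D\Phi_\delta(R)\ge\Pi/2$ at $\delta_-$, and that
$D\Phi_\delta(R)\le-\Pi/2$ at $\delta_+$. On this interval $\Pi$,
$\e$ and $\delta^\mu$ are comparable, uniformly in $k$. Since
$\delta_+\to0$ as $k\to\infty$, Lemma \ref{match} applies for all
large $k$. This gives the metrics in (ii).

\medskip

It remains to distinguish the metrics. They all satisfy $\Ric=g$, so a
homothety between two of them is an isometry.

The radii $f_i$ of the Ricci-flat solution in Lemma \ref{bubble} are
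not all affine in $t$. For small $\bar\delta$, each of our metrics
thus has a sectional curvature $-f_i''/f_i$ of size comparable to
$\delta^{-2}$, and in particular of absolute value greater than $1$.
By \cite{zi}, the homogeneous Einstein metrics on our manifolds in
dimension greater than $15$ are the symmetric ones, Jensen's metrics
on $S^{4r+3}$, and Ziller's metrics on $\CP^{2r+1}$. These have
positive sectional curvature, which is at most $1$ when $\Ric=g$.
Hence none of our metrics is homogeneous.

An orbit of the identity component of the isometry group is a
connected union of $G$-orbits. It has empty interior, so it is a
single $G$-orbit. An isometry between two of our metrics therefore
maps singular orbits to singular orbits. We may assume $m>d$, so that
$\dim\Sigma_0>\dim\Sigma_1$ and the two cannot be exchanged.

In cases (H) and (C), the number $\dim\Sigma_1=4j+3-a$ determines $j$.
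In case (S), the orbit $\Sigma_0$ is a sphere $S^{4k+3}$ whose Hopf
fibres are round of radius $\delta$. They are tangent to the
eigenspace of the largest Ricci eigenvalue of $\Sigma_0$, so the
metric of $\Sigma_0$ determines $\delta$.
\end{proof}

\noindent{\bf Remark.} The antipodal map is an isometry of every
metric \eqref{ansatz} on $S^n$. Hence Theorem \ref{main}(i) also holds
for $\RP^n$, and we obtain a statement covering all four families.

\begin{ecor}\label{cross}
For every integer $\nu$, all but finitely many compact rank one
symmetric spaces carry at least $\nu$ pairwise non-homothetic
inhomogeneous Einstein metrics of cohomogeneity one.
\end{ecor}

\begin{proof}
For spheres and real projective spaces, use Theorem \ref{main}(i) and
the remark above. For complex and quaternionic projective spaces,
apply Theorem \ref{main}(ii) with $j=5,\ldots,\nu+4$.
\end{proof}

\end{document}
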